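\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\A}{{\mathcal{A}}}
\newcommand{\CC}{{\mathcal{C}}}
\newcommand{\G}{{\mathcal{G}}}
\newcommand{\PP}{{\mathcal{P}}}
\newcommand{\SSS}{{\mathcal{S}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Rr}{R_{\mathrm{route}}}
\newcommand{\Rc}{R_{\mathrm{code}}}
\newcommand{\Rs}{R_{\mathrm{cut}}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\head}[2]{\vspace{1ex}\noindent\textbf{#1} (\textbf{#2}).}
\newcommand{\pf}{\vspace{1ex}\noindent\textit{Proof}: }
\newcommand{\eop}{\hspace*{\fill}$\Box$\vspace{1ex}}

\begin{document}

\title{Network Codes on Undirected Graphs: \\ Local Reducibility and the Cut-Set Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that the coding capacity of an undirected network can be smaller than its cut-set bound by an unbounded factor.

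When one group of messages is removed from a code on a graph, what remains is locally reducible. Alternating such reductions with random contractions of the graph gives a capacity bound in which the contributions of different length scales add. The bound holds for nonlinear and interactive codes with vanishing error probability.

There are $n$-vertex multiple-unicast networks whose sparsest cut exceeds their coding capacity by a factor $\Omega(\sqrt{\log n})$. For multiple multicast sessions the worst-case factor is $\Theta(\log n)$, and it occurs on the square grid. On the same grid, a matrix may have off-diagonal ranks at most five times the corresponding cut sizes, and yet have no realization with state spaces of bounded dimension.
\end{abstract}

\section{Introduction}

For one source and one sink, the capacity of a network is the capacity of its smallest cut. For one source and many sinks in an undirected network, the smallest cut still determines the capacity to within a factor of two \cite{LLL}.

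With several sessions, much less is known. Let $\Rr$ and $\Rc$ be the largest fractions of the demands that can be met simultaneously by routing and by network coding \cite{ACLY}, and let $\Rs$ be the cut-set bound, also called the sparsest cut. For $k$ unicast sessions in an undirected network,
$$
\Rr \le \Rc \le \Rs \le O(\log k)\, \Rr
$$
\cite{LLR, AR}, and the logarithmic factor is attained on expanders \cite{LR}. The problem is to locate $\Rc$ in this range. Li and Li \cite{LL} and Harvey, Kleinberg and Rasala Lehman \cite{HKL} conjectured that it is always at the bottom. However, it has been hard even to show that it is not always near the top.

The first separation was found on the five-vertex network of Okamura and Seymour, where entropy inequalities give $\Rs/\Rc = 4/3$ \cite{HKL, JVY, KS}. Adler \emph{et al.}\ \cite{AHJKL} extended the argument to an infinite class of bipartite networks. To our knowledge, all separations proved so far are by constant factors. The amplification theorem of Braverman, Garg and Schvartzman \cite{BGS} and the multicast examples of Braverman and He \cite{BH} concern the other ratio, $\Rc/\Rr$. Can coding then always achieve a fixed fraction of the cut-set bound?

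We show that it cannot. Our main result (Theorem 5) is a family of undirected multiple-unicast networks with $n$ vertices and $k$ sessions for which
$$
\Rs/\Rc = \Omega(\sqrt{\log n}) = \Omega(\sqrt{\log k}).
$$
The result is unconditional. It neither uses nor decides the conjecture of \cite{LL, HKL}.

The idea comes from the theory of codes on graphs. Forney and Gluesing-Luerssen \cite{FGL}, building on work of Koetter \cite{K02}, showed that an unobservable or uncontrollable linear realization is \emph{locally reducible}: one of its state spaces can be made smaller without changing the code. Their aim was to simplify realizations. We use the same operation to prove that realizations must be large. If we discard the messages that travel only a short distance, then the realization becomes reducible, by an amount that we can count. We reduce it, contract the graph to the next length scale, and repeat. The original realization must have been large enough to pay for all of the reductions.

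We first carry out this argument for linear realizations. We then replace dimensions by conditional entropies, and obtain a bound for arbitrary network codes.

Next we apply these bounds to the square grid. For multicast sessions we obtain a gap of order $\log n$, which is the largest possible. The same example answers a question of Chandrasekaran, Epperly and Govindarajan \cite{CEG} on rank-structured matrices.

Finally, for unicast sessions we use a grid with many sheets, which is a variant of the diamond-fold graphs of Lee and Sidiropoulos \cite{LS}. Here most of the work is to show that the network has no sparse cut.

The worst-case values of $\Rs/\Rc$ over undirected $n$-vertex networks now stand as follows. The lower bounds in the second row are proved in this paper.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{r|c|c|}
\multicolumn{1}{r}{} & \multicolumn{1}{c}{unicast} & \multicolumn{1}{c}{multicast} \\ \cline{2-3}
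one session & $1$ & at most $2$ \\ \cline{2-3}
many sessions & $\Omega(\sqrt{\log n})$ and $O(\log n)$ & $\Theta(\log n)$ \\ \cline{2-3}
\end{tabular}
\end{center}

\section{Networks, codes, and realizations}

In this section we fix the model and state the earlier results that we use.

\subsection{Networks and cuts}

A \emph{network} consists of a finite undirected graph $\G = (V,E)$, a capacity $c(e) > 0$ for each edge, and a finite list of \emph{sessions}. Parallel edges are allowed, but loops are not. Session $i$ has a source, a nonempty set of sinks different from the source, and a demand $d_i > 0$. The source and the sinks are its \emph{terminals}. A general session is called a \emph{multicast} session, and one with a single sink is called a \emph{unicast} session.

For $X \subseteq V$, let $\delta X$ be the set of edges with exactly one end in $X$, and let $c(\delta X)$ be their total capacity. Let $d(X)$ be the total demand of the sessions that have terminals both inside and outside $X$. The \emph{cut-set bound} is
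$$
\Rs = \min_{X :\, d(X) > 0} \frac{c(\delta X)}{d(X)}.
$$

An edge \emph{crosses} a partition $\PP$ of $V$ if its ends lie in different parts. We write $\nu_i(\PP)$ for the number of parts that contain a sink of session $i$ but not its source. This is one less than the number of parts that contain terminals of the session.

\subsection{Network codes}

In a \emph{code} of rate $R$ and block length $b \ge 1$, the source of session $i$ holds a message $M_i$. The messages are independent and uniform on finite sets, with $H(M_i) \ge bRd_i$.

The code specifies a finite sequence of \emph{transmissions} $Y_1, Y_2, \ldots$ with finite alphabets. Transmission $t$ is sent along a specified edge $e_t$, from one end (its \emph{tail}) to the other (its \emph{head}). It is an arbitrary function of the messages held by its tail and of the earlier transmissions received there. An edge may be used any number of times in both directions, provided that
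$$
\sum_{t :\, e_t = e} H(Y_t) \le b\, c(e).
$$
This constraint holds in particular if it holds with log alphabet sizes in place of entropies. At the end, each sink of session $i$ estimates $M_i$ from the messages that it holds and the transmissions that it has received.

The rate $R$ is \emph{achievable} if for every $\varepsilon > 0$ there is a code of rate $R$ in which each estimate is wrong with probability at most $\varepsilon$. The \emph{coding capacity} $\Rc$ is the supremum of the achievable rates.

The \emph{routing capacity} $\Rr$ is the largest $R$ for which trees can be packed fractionally within the edge capacities so that session $i$ gets total weight $Rd_i$, each of its trees containing all of its terminals. It is standard that $\Rr \le \Rc \le \Rs$.

\subsection{Linear realizations}

We follow \cite{F01, FGL}. All vector spaces are finite-dimensional over a field $\F$. A (normal linear) \emph{realization} on $\G$ assigns a \emph{symbol space} $\A_v$ to each vertex and a \emph{state space} $\SSS_e$ to each edge. It also assigns to each vertex $v$ a \emph{constraint code}, which is a subspace of $\A_v \times \prod_{e \ni v} \SSS_e$. A \emph{configuration} is an assignment $(\mathbf{a}, \mathbf{s})$ of symbols and states that satisfies all of the constraints. The realized code $\CC$ consists of the vectors $\mathbf{a}$ that occur in configurations. We call $\sum_e \dim \SSS_e$ the \emph{size} of the realization.

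For $X \subseteq V$, the \emph{projection} $\CC_{|X}$ consists of the restrictions to $X$ of all codewords. The \emph{cross-section} $\CC_{:X}$ consists of the restrictions of those codewords that vanish outside $X$. We have $(\CC_{|X})^\perp = (\CC^\perp)_{:X}$. Every realization of $\CC$ has a dual realization, which realizes $\CC^\perp$ on the same graph with the same state space dimensions \cite{F01}.

A realization may be \emph{contracted} along a partition $\PP$. Each part $X$ becomes one vertex. Its constraint code consists of those values of the symbols in $X$ and the states on $\delta X$ that can be extended to the edges inside $X$ so as to satisfy the constraints in $X$. The realized code does not change, and only the state spaces of the edges that cross $\PP$ remain.

\subsection{Local reducibility}

The \emph{unobservable space} of a realization is the space $\SSS^u$ of all $\mathbf{s}$ such that $(\mathbf{0}, \mathbf{s})$ is a configuration. The following lemma is \cite[Theorem 9]{FGL}, applied repeatedly. We include its short proof.

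\head{Lemma 1}{Local reduction} If $\dim \SSS^u \ge \kappa$, then the state spaces can be restricted to subspaces so that the size falls by $\kappa$ and the realized code is unchanged.

\pf Take $\mathbf{s} \in \SSS^u$ and an edge $e$ with $s_e \ne 0$. Trim $\SSS_e$ to a hyperplane that does not contain $s_e$. Any configuration can be moved into the trimmed realization by subtracting a multiple of $(\mathbf{0}, \mathbf{s})$, and this does not affect its symbols. Both the size and $\dim \SSS^u$ fall by exactly one. Repeat $\kappa$ times. \eop

\section{Repeated local reduction}

In this section we prove two bounds, one for linear realizations and one for arbitrary network codes. Both proofs alternate a reduction with a contraction. The contractions are random, so that it does not matter on which edges the reductions occur.

\subsection{Halving sequences}

A \emph{halving sequence} for $\G$ is a random sequence of partitions $\PP_0, \PP_1, \ldots, \PP_L$ of $V$ such that:
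\begin{itemize}
\item[(a)] $\PP_0$ is the partition into single vertices;
\item[(b)] each part of $\PP_j$ is a union of parts of $\PP_{j-1}$;
\item[(c)] given $\PP_0, \ldots, \PP_{j-1}$, each edge that crosses $\PP_{j-1}$ crosses $\PP_j$ with probability at most $1/2$.
\end{itemize}

\vspace{1ex}\noindent
\textbf{Example 1} (shifted squares; compare \cite{Arora}). Let $N \ge 2^{L+1}$ be a power of two. Let $\G$ be the square grid on $\{0, \ldots, N-1\}^2$, or the torus grid on $(\Z/N\Z)^2$. Choose $a$ uniformly from $\{0, \ldots, 2^L - 1\}^2$, and let $\PP_j$ be the partition induced by the squares
$$
a + 2^j m + \{0, \ldots, 2^j - 1\}^2, \qquad m \in \Z^2.
$$
An edge along which the $i$th coordinate changes from $u-1$ to $u$ crosses $\PP_j$ if and only if $u \equiv a_i \pmod{2^j}$. The partitions $\PP_0, \ldots, \PP_{j-1}$ depend only on $a \bmod 2^{j-1}$. Given this residue, the next binary digit of $a_i$ is uniform, so (c) holds.

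More generally, suppose that $\G$ has a map to the torus grid that takes vertices to vertices and edges to edges. Delete the edges whose images cross the $j$th partition of the torus, and let $\PP_j$ be the partition of $\G$ into the remaining connected components. Each part lies over one square, so an edge crosses $\PP_j$ if and only if it was deleted. This is therefore also a halving sequence. \eop

\subsection{The bound for linear realizations}

For a linear code $\CC$ and a partition $\PP$, define
$$
\kappa(\CC, \PP) = \dim \CC - \sum_{X \in \PP} \dim \CC_{:X}.
$$
Suppose that each symbol space is a product $\A_v = \A_v^0 \times \cdots \times \A_v^L$, and that $\CC = \CC^0 \times \cdots \times \CC^L$ with $\CC^j \subseteq \prod_v \A_v^j$. We call $j$ the \emph{level} of $\CC^j$ and of its symbols.

\head{Theorem 1}{Size of linear realizations} For every halving sequence and every realization of $\CC^0 \times \cdots \times \CC^L$ on $\G$,
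$$
\sum_{e \in E} \dim \SSS_e \ \ge\ \sum_{j=0}^L 2^j\, \E\, \kappa(\CC^j, \PP_j).
$$

\pf At stage $j$ we have a realization of $\CC^j \times \cdots \times \CC^L$ whose vertices are the parts of $\PP_j$, and which depends only on $\PP_0, \ldots, \PP_j$. Let $W_j$ be its size. At stage $0$ we take the given realization.

Consider the configurations at stage $j$ whose symbols of levels greater than $j$ vanish. They form a space that projects onto $\CC^j$. If such a configuration has all states zero, then its restriction to any one part, extended by zero, is again a configuration. Its image therefore lies in $\prod_{X \in \PP_j} \CC^j_{:X}$. Hence the state vectors of these configurations form a space of dimension at least $\kappa_j = \kappa(\CC^j, \PP_j)$.

Now project the level-$j$ symbols out of every constraint code. The result realizes $\CC^{j+1} \times \cdots \times \CC^L$, and the state vectors just found are unobservable in it. By Lemma 1 we can reduce its size to $W_j - \kappa_j$. We make this reduction before $\PP_{j+1}$ is revealed, and then contract along $\PP_{j+1}$. By (c),
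$$
\E W_{j+1} \le \tfrac12 (\E W_j - \E \kappa_j).
$$
This also holds for $j = L$ if we put $W_{L+1} = 0$. Multiply by $2^{j+1}$ and sum over $j$. \eop

Applying Theorem 1 to the dual realization, we may replace $\kappa(\CC, \PP)$ throughout by
$$
\kappa(\CC^\perp, \PP) = \sum_{X \in \PP} \dim \CC_{|X} - \dim \CC.
$$
In this dual form, the level-$j$ symbols are frozen at zero. The constraints then become dependent, which is uncontrollability in the sense of \cite{FGL}, and the reduction merges states. For the repetition code on the terminals of session $i$, the dual count is exactly $\nu_i(\PP)$.

\subsection{The bound for arbitrary network codes}

The dual form extends to nonlinear codes. Freezing a message becomes conditioning on it. The dimension of a reduced state space becomes the entropy of a transmission, conditioned on what the receiving part already knows. For a single partition, the computation below is the usual chain-rule proof of the cut-set bound \cite{CT}. The new step is the passage from one partition to the next.

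\head{Theorem 2}{Capacity bound} Assign to each session $i$ a level $j(i) \in \{0, \ldots, L\}$. Then, for every halving sequence,
$$
\Rc \sum_i 2^{j(i)}\, d_i\, \E\, \nu_i(\PP_{j(i)}) \ \le\ \sum_{e \in E} c(e).
$$

\pf Fix a code of rate $R$, block length $b$ and error probability at most $\varepsilon \le 1/2$. All entropies below are computed for fixed partitions, and $\E$ denotes the average over the partitions.

Write $M^j$, $M^{<j}$ and $M^{\le j}$ for the lists of messages of the indicated levels. For $X \subseteq V$, let $M(X)$ be the list of messages with sources in $X$. Let $Y(X)$ be the list of transmissions that \emph{enter} $X$, meaning that the head is in $X$ and the tail is not. Let $K_t(X)$ consist of $M(X)$ and the members of $Y(X)$ that precede $Y_t$.

By induction on time, $K_t(X)$ determines every transmission before $Y_t$ that has its head or its tail in $X$. Consequently,
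\begin{equation}\label{mono}
X' \subseteq X \quad \Rightarrow \quad K_t(X') \text{ is a function of } K_t(X).
\end{equation}
In the same way, the estimates made in $X$ are functions of $M(X)$ and $Y(X)$.

Let $X_{j,t}$ be the part of $\PP_j$ that contains the head of transmission $t$. Define the sizes before and after the $j$th reduction by
\begin{align*}
W_j &= \sum_{t :\, e_t \text{ crosses } \PP_j} H\bigl(Y_t \mid K_t(X_{j,t}), M^{<j}\bigr), \\
W'_j &= \sum_{t :\, e_t \text{ crosses } \PP_j} H\bigl(Y_t \mid K_t(X_{j,t}), M^{\le j}\bigr).
\end{align*}
The capacity constraints give $W_0 \le b \sum_e c(e)$.

\emph{Reduction.} Group the transmissions according to the part that they enter. By the chain rule,
$$
W_j = \sum_{X \in \PP_j} H\bigl(Y(X) \mid M(X), M^{<j}\bigr),
$$
and similarly for $W'_j$. Therefore
$$
W_j - W'_j = \sum_{X \in \PP_j} I\bigl(M^j ; Y(X) \mid M(X), M^{<j}\bigr).
$$
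Fix $X$, and let $J$ be the set of level-$j$ sessions that have a sink in $X$ and their source outside $X$. Their messages $M_J$ are independent of $(M(X), M^{<j})$. The term for $X$ is thus at least
$$
H(M_J) - H\bigl(M_J \mid Y(X), M(X), M^{<j}\bigr) \ \ge\ \sum_{i \in J} \Bigl( H(M_i) - H\bigl(M_i \mid Y(X), M(X)\bigr) \Bigr).
$$
By Fano's inequality, the $i$th summand is at least $(1 - \varepsilon) H(M_i) - h(\varepsilon)$, where $h$ is the binary entropy function. This is at least $b r_i$, where $r_i = (1 - \varepsilon) R d_i - h(\varepsilon)$. A session $i$ of level $j$ belongs to $J$ for exactly $\nu_i(\PP_j)$ parts $X$, so
\begin{equation}\label{red}
W_j - W'_j \ \ge\ b \sum_{i :\, j(i) = j} r_i\, \nu_i(\PP_j).
\end{equation}

\emph{Contraction.} A transmission that occurs in $W_{j+1}$ also occurs in $W'_j$, and both sums condition on the same messages $M^{\le j}$. Since $X_{j,t} \subseteq X_{j+1,t}$, (\ref{mono}) shows that its term in $W_{j+1}$ is at most its term in $W'_j$. The terms of $W'_j$ depend only on $\PP_j$. Hence (c) gives
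\begin{equation}\label{con}
\E W_{j+1} \le \tfrac12\, \E W'_j.
\end{equation}
This also holds for $j = L$ if we put $W_{L+1} = 0$.

From (\ref{red}) and (\ref{con}),
$$
2^j\, \E W_j - 2^{j+1}\, \E W_{j+1} \ \ge\ b \sum_{i :\, j(i) = j} 2^j r_i\, \E\, \nu_i(\PP_j).
$$
Sum over $j$, divide by $b$, and let $\varepsilon \to 0$. \eop

The cut-set bound, applied to the parts of $\PP_j$, shows that the contribution of any one level is at most the total capacity. Theorem 2 shows that the same is true of the sum over all levels. To exploit this, we need networks in which no single cut is heavily loaded by many levels at once.

\section{The square grid}

In this section we give a simple example in which every level contributes equally to Theorems 1 and 2, while each cut feels only a bounded total load.

\subsection{A multicast network}

\noindent
\textbf{Example 2} (lattice sessions). Let $L \ge 1$ and $N = 2^{L+1}$. Take the $N \times N$ square grid with unit capacities. For $1 \le j \le L$ and $0 \le u < 2^j$, introduce a session of level $j$ and demand $1$, whose terminals are the vertices $(x,y)$ with
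$$
x \equiv u, \qquad y \equiv u + 2^{j-1} \pmod{2^j}.
$$
Any one of them may be the source. This session has $N^2/4^j \ge 4$ terminals, and they lie in distinct squares of the partition $\PP_j$ of Example 1. At a terminal of level $j$, the largest power of two dividing $y - x$ is $2^{j-1}$. It follows that different sessions have disjoint sets of terminals. \eop

\head{Lemma 2}{Cuts in the grid} In Example 2, $d(X) \le 5 |\delta X|$ for every $X \subseteq V$.

\pf There are fewer than $N$ sessions, so we may assume that $|\delta X| < N$. Then some row and some column contain no edge of $\delta X$. They meet, so they lie on the same side of the cut. Replacing $X$ by its complement if necessary, we may assume that they lie outside $X$. Then $X$ contains no whole row or column.

Let $X'$ be a connected component of $X$, and let $m$ be the total number of rows and columns that it meets. Each of these contains an edge of $\delta X'$, so $m \le |\delta X'|$. Choose $J$ with $m \le 2^J < 2m$. There are fewer than $2^{J+1} < 4m$ sessions of level at most $J$.

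Every terminal of a higher level has $y - x \equiv 0 \pmod{2^J}$. On $X'$, the values of $y - x$ lie among $m-1$ consecutive integers. The terminals of higher levels in $X'$ therefore lie on one diagonal, and there are at most $m$ of them.

Thus $X'$ contains terminals of at most $5|\delta X'|$ sessions. The sets $\delta X'$ partition $\delta X$, so the lemma follows by summing over the components. \eop

\head{Theorem 3}{Multicast gap} The network of Example 2 has $\Rs \ge 1/5$ and $\Rc \le 8/(3L)$. The largest value of $\Rs/\Rc$ over connected undirected networks with at most $n$ vertices is $\Theta(\log n)$.

\pf The first inequality is Lemma 2. There are $2^j$ sessions of level $j$, and each has $\nu_i(\PP_j) = N^2/4^j - 1 \ge \frac34 N^2/4^j$. Theorem 2 therefore gives $\Rc \cdot \frac34 L N^2 \le 2N^2$. Since the grid has $4^{L+1}$ vertices, the largest ratio is $\Omega(\log n)$.

The matching upper bound is a known consequence of the following theorem of R\"acke \cite{R08}. Every capacitated $n$-vertex graph has a random tree with leaf set $V$, together with a map of tree nodes to vertices (fixing the leaves) and of tree edges to connecting paths, with this property: if each tree edge carries the capacity of the cut of $\G$ that it defines, then the expected load on each edge $e$ is $O(\log n)\, c(e)$.

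Route session $i$ at rate $\Rs d_i$ along the subtree spanned by its terminals. A tree edge that defines the cut $X$ carries $\Rs\, d(X) \le c(\delta X)$. Mapping to $\G$ and averaging, we obtain $\Rs \le O(\log n)\, \Rr$. \eop

\subsection{Rank-structured matrices}

Let $A$ be a matrix whose rows and columns are indexed by $V$. In the terminology of \cite{CEG}, $A$ has a \emph{graph-induced rank structure} with constant $r$, or is GIRS-$r$, if each submatrix $A[V \setminus X, X]$ has rank at most $r |\delta X|$.

On a path, such matrices have state-space representations with state dimension at most $r$ in each direction. The question raised in \cite{CEG} is whether they have comparably small representations on other graphs, in particular on the meshes that arise from partial differential equations. A system of linear equations for $\mathbf{y} = A\mathbf{x}$ in which neighboring vertices share state variables is a realization of the code $\{(\mathbf{x}, A\mathbf{x})\}$, with symbols $(x_v, y_v)$ at vertex $v$. The next theorem therefore gives a negative answer, already for the two-dimensional mesh.

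\head{Theorem 4}{Rank structure and state dimension} Let $N = 2^{L+1}$. Over every field there is a symmetric GIRS-$5$ matrix $A$ on the $N \times N$ grid such that, in every realization of $\{(\mathbf{x}, A\mathbf{x})\}$ on the grid, the average state space dimension is at least $L/2$.

\pf Put $A_{vv'} = 1$ if $v$ and $v'$ are terminals of the same session of Example 2, and $A_{vv'} = 0$ otherwise. The rank of $A[V \setminus X, X]$ is $d(X)$, so $A$ is GIRS-$5$ by Lemma 2.

The code is a product of codes $\CC^j$ on the terminals of level $j$, together with a factor $\CC^0$ on the remaining vertices. For $j \ge 1$ we have $\dim \CC^j = N^2/2^j$.

Suppose that a word of $\CC^j$ vanishes outside a square $X$ of $\PP_j$. For a level-$j$ terminal $v \in X$, all other terminals $v'$ of its session lie outside $X$, so $x_v = y_{v'} = 0$. Hence $\CC^j_{:X} = \{\mathbf{0}\}$ and $\kappa(\CC^j, \PP_j) = N^2/2^j$. By Theorem 1, every realization has size at least $LN^2$. The grid has fewer than $2N^2$ edges. \eop

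\section{Multiple unicast sessions}

In this section we prove the main result. In Example 2 the levels were kept apart by giving each session many terminals. With only two terminals per session, we obtain a similar effect by splitting the grid into sheets, and placing the source and the sink over the same point on different sheets.

The construction is adapted from Lee and Sidiropoulos \cite{LS}, who used graphs of this kind to prove a lower bound of order $\sqrt{\log n/\log\log n}$ for embeddings of doubling metrics into $L_1$. Such a bound separates cuts from routing, and Theorem 2 is what allows us to separate cuts from coding. We prove the cut estimate that we need directly. The strategy of examining a cut along straight lines comes from Cheeger, Kleiner and Naor \cite{CKN} and from \cite{LS}.

\subsection{The folded torus}

Let $L \ge 4$ and $N = 2^{L+5}$, and put $w_j = 2^{j+1}$ for $1 \le j \le L$. For each $j$, divide the torus $(\Z/N\Z)^2$ into square \emph{tiles} of side $16 w_j$. The central $w_j \times w_j$ square of each tile is called a \emph{window} of level $j$.

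Take one copy of the torus grid for each $\omega \in \F_2^L$. We call these copies \emph{sheets}. Identify the vertices $(z, \omega)$ and $(z, \omega')$ if $\omega_j = \omega'_j$ for every $j$ such that $z$ lies in a window of level $j$. Write $[z, \omega]$ for the resulting vertex. Keep all edges of all sheets, each with capacity $1$. The total capacity is $2N^2 2^L$.

Let $\omega^{(j)}$ denote $\omega$ with its $j$th coordinate changed. The sheets $\omega$ and $\omega^{(j)}$ are separate over the windows of level $j$, and are glued together everywhere else.

For each $j$, each point $z$ in a window of level $j$, and each $\omega$ with $\omega_j = 0$, introduce a unicast session from $[z, \omega]$ to $[z, \omega^{(j)}]$, with level $j$ and demand $2^{-j}$. We call this network the \emph{folded torus} $\G_L$. Its numbers of vertices and sessions satisfy
\begin{equation}\label{size}
2^{2L+10} \le n \le 2^{3L+10}, \qquad k = L \cdot \frac{N^2}{256} \cdot 2^{L-1} = L\, 2^{3L+1}.
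\end{equation}

\head{Lemma 3}{Capacity of the folded torus} The network $\G_L$ satisfies
$$
\frac{1}{2L} \le \Rr \le \Rc \le \frac{4096}{L}.
$$

\pf Route each session of level $j$ to the right in sheet $\omega$ until it leaves its window, and then back in sheet $\omega^{(j)}$. An edge is used by at most $w_j$ sessions of level $j$, and their total demand is at most $2$. This proves the lower bound.

For the upper bound, use the halving sequence that Example 1 associates with the map $[z, \omega] \mapsto z$. A window of level $j$ has side $2^{j+1}$. Whatever the shift, it contains a whole square of the $j$th partition of the torus, and this square covers a quarter of the window. On the vertices over this square, the coordinate $\omega_j$ is well defined and is constant along edges. Hence every level-$j$ session over the square has $\nu_i(\PP_j) = 1$.

Since $2^{j(i)} d_i = 1$ for all $i$, Theorem 2 gives $\Rc \cdot k/4 \le 2N^2 2^L$. Now use (\ref{size}). \eop

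\subsection{Reversals and centers}

A cut of $\G_L$ induces a two-coloring of each sheet. We need two lemmas about a single coloring $f : (\Z/N\Z)^2 \to \{0,1\}$. Let $\per(f)$ be the number of grid edges whose ends have different colors.

Extend $f$ to the continuous torus $(\R/N\Z)^2$ by making it constant on each unit square $z + [0,1)^2$. Tiles and windows are now regarded as unions of unit squares. We write $|\cdot|$ for area and $\|\cdot\|$ for the maximum norm. Let
$$
Q = \{u \in \R^2 : 1 < \|u\| < 7\}, \qquad |Q| = 192.
$$
For a point $x$ and a level $j$, define
\begin{align*}
\theta_j^f(x) &= \bigl|\{u \in Q : f(x - w_j u) = f(x + w_j u)\}\bigr|, \\
\beta_j^f(x) &= \bigl|\{u \in Q : f(x - w_j u) = f(x + w_j u) \ne f(x)\}\bigr|.
\end{align*}
Thus $\beta_j^f$ measures \emph{reversals}, where the color changes along a line and then changes back. If $\theta_j^f(x)$ is small, then reflection in $x$ nearly exchanges the two colors, and we think of $x$ as a \emph{center}. A half-plane has no reversals, and its centers lie close to its boundary line.

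The first lemma says that the perimeter pays for the reversals at all scales together.

\head{Lemma 4}{Reversals} For every coloring $f$,
$$
\sum_{j=1}^L \frac{1}{w_j} \int \beta_j^f(x)\, dx \ \le\ 1344 \per(f).
$$

\pf Let $\rho(v) = |\{x : f(x+v) \ne f(x)\}|$. Move from $x$ to $x + v$ first horizontally and then vertically. A given unit segment of the boundary between the colors is crossed for a set of $x$ of area at most $\|v\|$. Hence $\rho(v) \le \|v\| \per(f)$.

The indicator of the event $f(x-v) = f(x+v) \ne f(x)$ equals
$$
\tfrac12 \bigl( |f(x-v) - f(x)| + |f(x) - f(x+v)| - |f(x-v) - f(x+v)| \bigr).
$$
Its integral over $x$ is $\rho(v) - \rho(2v)/2$. Therefore
$$
\frac{1}{w_j} \int \beta_j^f(x)\, dx = \int_Q \left( \frac{\rho(w_j u)}{w_j} - \frac{\rho(2 w_j u)}{2 w_j} \right) du.
$$
Since $w_{j+1} = 2w_j$, the sum over $j$ telescopes. It is at most $\int_Q \rho(w_1 u)/w_1 \, du \le 192 \cdot 7 \per(f)$. \eop

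The second lemma says that centers are rare. It uses the inequality of Raikov and Kneser \cite{Kn}: if $S$ and $S'$ are nonempty compact subsets of the circle $\R/\Delta\Z$, with Lebesgue measures $s$ and $s'$, then $S + S'$ has measure at least $\min\{\Delta, s + s'\}$.

\head{Lemma 5}{Centers} Let $0 < \eta \le 1/2$. The set of points $x$ in the windows of level $j$ at which $\theta_j^f(x) \le \eta$ has area at most $800\, \eta\, w_j \per(f)$.

\pf Consider one window. Put the origin at its center and take $w = w_j$ as the unit of length, so that the closed window is $B = [-\frac12, \frac12]^2$ and its tile is $[-8,8]^2$. Let $\Gamma = \{x \in B : \theta_j^f(x) \le \eta\}$. The function $\theta_j^f$ is continuous, so $\Gamma$ is compact. Let $\gamma$ be its area in these units. We may assume that $\gamma > 0$. Define the frame
$$
F = \{y : 3 \le \|y\| \le 5\}.
$$

(a) \emph{Two centers give an approximate period.} We claim that for $x, x' \in \Gamma$,
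\begin{equation}\label{period}
\bigl|\{y \in F : f(y + 2(x' - x)) \ne f(y)\}\bigr| \le 2\eta.
\end{equation}
Reflection in $x$ takes $y$ to $2x - y$, and reflection in $x'$ takes this point to $y + 2(x' - x)$. For $y \in F$, both $y - x$ and $x' - (2x - y)$ lie in $Q$. Each reflection therefore changes the color, except for a set of $y$ of area at most $\eta$. This proves (\ref{period}).

(b) \emph{A few such periods make up a long translation.} Some horizontal section of $\Gamma$ has measure at least $\gamma$. Translate it to a compact set $\Lambda \subseteq [0, \Delta]$ that contains $0$ and $\Delta$. Then $\gamma \le \Delta \le 1$. Let $m = \lceil \Delta/\gamma \rceil \le 2/\gamma$. By the Raikov--Kneser inequality, the $m$-fold sum of $\Lambda$ has full measure in $\R/\Delta\Z$. It is closed, so it is the whole circle.

Given $u \in [\frac72, \frac92]$, write $u \equiv \lambda_1 + \cdots + \lambda_m \pmod \Delta$ with $\lambda_i \in \Lambda$. Start at $0$. At step $i$, add $\lambda_i$ or $\lambda_i - \Delta$, whichever keeps the position in $[0, \Delta)$. Then take $\lfloor u/\Delta \rfloor$ steps of length $\Delta$. This walk ends at $u$ and stays in $[0,u]$. It has at most $7/\gamma$ steps, and each step lies in $\Lambda - \Lambda$.

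Doubling the walk, we see that a horizontal translation by any length in $[7,9]$ is a succession of at most $7/\gamma$ translations of the kind in (\ref{period}). All intermediate positions lie between the initial and final positions. The same holds for vertical translations, by using a vertical section of $\Gamma$.

(c) \emph{Comparison of two opposite corners.} Fix $x \in \Gamma$. Let $U = x - (4,4) + B$ and $U' = x + (4,4) + B$. Choose $y \in U$ and $y' \in U'$ independently and uniformly, and let $p$ be the probability that $f(y) \ne f(y')$.

Reflection in $x$ exchanges $U$ and $U'$, and $U' - x \subseteq Q$. The mean values $\alpha$ and $\alpha'$ of $f$ on these two unit squares therefore satisfy $|\alpha + \alpha' - 1| \le \eta$. Hence
\begin{equation}\label{plow}
p = \alpha + \alpha' - 2\alpha\alpha' \ \ge\ \frac{1 - (\alpha + \alpha' - 1)^2}{2} \ \ge\ \frac38.
\end{equation}

On the other hand, join $y$ to $y'$ by a horizontal segment followed by a vertical segment. This path lies in $F$, and $\sigma = y' - y$ lies in $[7,9]^2$. Fix $\sigma$. By (b), the path breaks into at most $14/\gamma$ translations to which (\ref{period}) applies, and these translations do not depend on $y$. Thus
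$$
\bigl|\{y \in U : y + \sigma \in U',\ f(y + \sigma) \ne f(y)\}\bigr| \le 28\eta/\gamma.
$$
Integrating over $\sigma$ gives $p \le 112\eta/\gamma$. With (\ref{plow}), this yields $\gamma \le 300\eta$.

(d) \emph{Charging to the perimeter.} Return to the original unit of length. The random path in (c) stays in the interior of the tile. The height of its horizontal segment and the abscissa of its vertical segment are each uniform on an interval of length $w$. It therefore crosses any given unit segment of the color boundary with probability at most $1/w$.

By (\ref{plow}), the number $P$ of bichromatic grid edges with both ends in the tile is at least $3w/8$. The area of the centers in the window is consequently
$$
\gamma w^2 \le 300\, \eta\, w^2 \le 800\, \eta\, w P.
$$
The tiles of level $j$ are disjoint, so the lemma follows by summing over them. \eop

\subsection{The gap between coding and cuts}

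The two lemmas fit together as follows. If two sheets agree outside a window but disagree at a point inside it, then either that point is a center, or one of the two sheets has many reversals there.

\head{Theorem 5}{Unicast gap} For every $L \ge 4$, the undirected multiple-unicast network $\G_L$ satisfies
$$
\Rs \ge \frac{1}{3500\sqrt{L}}, \qquad \Rc \le \frac{4096}{L}.
$$
Hence $\Rs/\Rc = \Omega(\sqrt{\log n}) = \Omega(\sqrt{\log k})$.

\pf By Lemma 3 and (\ref{size}), it remains only to bound $\Rs$. Let $X$ be any set of vertices. Define $f_\omega(z) = 1$ if $[z, \omega] \in X$, and $f_\omega(z) = 0$ otherwise. Let $D_{j,\omega}$ be the subset of the continuous torus on which $f_\omega$ and $f_{\omega^{(j)}}$ differ. It is contained in the windows of level $j$. We have
\begin{equation}\label{cd}
c(\delta X) = \sum_\omega \per(f_\omega), \qquad d(X) = \sum_\omega \sum_{j=1}^L \frac{|D_{j,\omega}|}{w_j}.
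\end{equation}
In the second formula, each separated session of level $j$ is counted twice, and $2/w_j$ is its demand.

Fix $j$ and $\omega$, and write $f = f_\omega$ and $g = f_{\omega^{(j)}}$. Let $x \in D_{j,\omega}$ and $u \in Q$. The points $x \pm w_j u$ lie in the same tile as $x$, but outside its window, so $f$ and $g$ agree at both of them. If these two points have the same color, then exactly one of $f(x)$ and $g(x)$ differs from that color. Thus
$$
\theta_j^f(x) = \beta_j^f(x) + \beta_j^g(x) \qquad \text{for all } x \in D_{j,\omega}.
$$

Let $\eta = 1/\sqrt{L} \le 1/2$. Apply Lemma 5 to the part of $D_{j,\omega}$ where $\theta_j^f \le \eta$, and Markov's inequality to the rest. This gives
$$
|D_{j,\omega}| \ \le\ 800\, \eta\, w_j \per(f) + \frac1\eta \int \bigl( \beta_j^f(x) + \beta_j^g(x) \bigr)\, dx.
$$
Divide by $w_j$, and sum over $j$ and $\omega$. For fixed $j$, each sheet occurs once as $f$ and once as $g$. By Lemma 4 and (\ref{cd}),
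$$
d(X) \ \le\ \Bigl( 800\, \eta L + \frac{2 \cdot 1344}{\eta} \Bigr) c(\delta X) \ =\ 3488 \sqrt{L}\; c(\delta X).
$$
Since $X$ was arbitrary, the theorem follows. \eop

Unequal demands and parallel edges are not essential. Replacing each session of level $j$ by $2^{L-j}$ sessions of demand $1$ divides both bounds of Theorem 5 by $2^L$, with the same proof. Subdividing every edge then leaves $\Rs$ unchanged. It cannot increase $\Rc$, because one end of the edge can simulate the new vertex. The numbers of vertices and sessions remain $2^{\Theta(L)}$. The same gap therefore occurs on simple graphs with unit capacities and unit demands.

\section{Conclusion}

The cut-set bound does not approximate the coding capacity of undirected networks to within any constant factor. For multicast sessions the worst-case factor is $\Theta(\log n)$, even on planar graphs. For unicast sessions it is at least of order $\sqrt{\log n}$. By Lemma 3, routing achieves a constant fraction of capacity on our unicast networks, although no cut can certify this.

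All of these lower bounds come from one observation: the local reductions that are available at different length scales can be made one after another, and their savings add.

We have not determined the exact order of the unicast gap, which lies between $\sqrt{\log k}$ and $\log k$. Our bound gains over the cut-set bound only by combining many scales, so a different argument appears to be needed for expanders with uniform demands. It would also be useful to know which graphs have halving sequences that make Theorem 2 tight to within a constant factor.

\end{document}
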